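\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\theoremstyle{plain}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{thm}{Theorem}[subsection]
\renewcommand{\thethm}{\thesubsection.\Alph{thm}}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem*{qssnonum}{Questions}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\CP}{\mathbb{C}P}
\newcommand{\RP}{\mathbb{R}P}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Hs}{\mathcal{H}}
\newcommand{\Wh}{\mathrm{Wh}}
\newcommand{\Diff}{\mathrm{Diff}}

\begin{document}
\title{Lagrangian non-uniqueness}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction and main results}

This paper asks to what extent a Lagrangian submanifold is determined by
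its first homology.

By a theorem of Gromov, a closed Lagrangian with finite first homology
does not fit into a Darboux chart. Seidel~\cite{Se} and Biran~\cite{Bi}
found that in certain symplectic manifolds such Lagrangians are very
rigid: a condition on $H_1$ forces the whole $\Z_2$-cohomology to be that
of one standard example. Later work has replaced cohomology by finer
invariants, and it became natural to expect that the standard example is
the only one. We show that this is false in ${\CP}^n$. In the other
direction, we bring Biran's restriction on Lagrangian spheres in
$\CP^r\times X$ to its optimal form when $X$ is closed.

\subsection{Lagrangian submanifolds of $\CP^n$}

Let $L\subset\CP^n$ be a closed connected Lagrangian with
$2H_1(L;\Z)=0$. Theorem~A of~\cite{Bi} says that $L$ has the
$\Z_2$-cohomology of $\RP^n$, as a ring if $n$ is even. Biran and
Cornea~\cite{BC2} obtained the ring for all $n$, and Damian~\cite{Da}
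determined the universal cover for odd $n$. Konstantinov and
Smith~\cite{KS} proved that $L$ is homotopy equivalent to $\RP^n$. Some
exotic smooth structures are excluded in~\cite{EKS}, and for $n=2$ the
embedding is unique up to Hamiltonian isotopy (see~\cite{BLW}).

Biran and Cornea~\cite[\S5.1]{BC1} conjectured that $L$ is homeomorphic
or diffeomorphic to $\RP^n$ and, in the strongest form, that it is
symplectically isotopic to the standard $\RP^n$. Our main result
disproves the strongest form. From now on we fix
\[
  \text{a prime } p\geq 29, \qquad n=2p^2+2p-5 .
\]
The smallest value is $n=1735$.

\begin{mainthm}\label{T:cpn}
There are Lagrangian submanifolds $L_0=\RP^n,L_1,\dots,L_{(p-1)/2}$ of
$\CP^n$ with the following properties.
\begin{enumerate}
\item Each $L_i$ is diffeomorphic to $\RP^n$, and is smoothly isotopic to
the standard $\RP^n\subset\CP^n$.
\item For $i\neq j$, no symplectomorphism of $\CP^n$ takes $L_i$ to
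$L_j$.
\end{enumerate}
\end{mainthm}

In particular $L_1$ is neither Hamiltonian isotopic nor Lagrangian
isotopic to $\RP^n$. The number of inequivalent Lagrangian real
projective spaces is unbounded as the dimension varies.

\subsection{Lagrangian spheres}

Let $X$ be a closed symplectic manifold with $\pi_2(X)=0$, and let
$r\geq1$. If $\dim_\C X=r+1$ then, after rescaling the form on $X$, the
product $\CP^r\times X$ contains a Lagrangian sphere~\cite{BCi}.
Theorem~D of~\cite{Bi} says that a Lagrangian sphere can exist only if
$\dim_\C X$ is an odd multiple of $r+1$ (see also~\cite{BKK}), and Biran
asked whether the higher multiples occur. They do not.

\begin{mainthm}\label{T:dim}
Every closed simply connected Lagrangian $L\subset\CP^r\times X$ has
$H^{2r+1}(L;\Z_2)\neq0$. In particular, if $\CP^r\times X$ contains a
Lagrangian sphere then $\dim_\C X=r+1$.
\end{mainthm}

In the remaining dimension uniqueness fails again. Normalize the form on
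$\CP^r$ as the reduction of the unit sphere. The standard Lagrangian
sphere in $\CP^r\times\C^{r+1}$ is $\{([z],\bar z):|z|=1\}$.

\begin{mainthm}\label{T:sphere}
Write $n=2r+1$, and let $X$ be $\C^{r+1}$ or the torus
$\R^{2r+2}/(3\Z)^{2r+2}$. Then $\CP^r\times X$ contains a Lagrangian
sphere which is smoothly isotopic, but not Lagrangian isotopic, to the
standard one.
\end{mainthm}

\subsection{Cotangent bundles}

The nearby Lagrangian conjecture was recently disproved in~\cite{OAI},
for the base $S^9\times S^{N-1}$ with $N$ large. Our examples are
supported over a single coordinate chart, and this gives counterexamples
over spheres.

\begin{mainthm}\label{T:nearby}
Each of $T^*S^n$ and $T^*\RP^n$ contains a closed exact Lagrangian which
is smoothly isotopic, but not Hamiltonian isotopic, to the zero section.
\end{mainthm}

\subsection{Discussion}

Our results leave the following open.

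\begin{qssnonum}
\begin{enumerate}
\item Is every Lagrangian with $2H_1=0$ in a complex projective space
homeomorphic, or diffeomorphic, to a real projective space? All our
examples are.
\item In which dimensions does Theorem~\ref{T:cpn} hold? We obtain an
infinite but sparse set. The method says nothing in even dimensions,
where the invariant cancels on the double cover.
\end{enumerate}
\end{qssnonum}

\subsection{Methods and ideas}

We detect knotting by the behaviour at infinity of a generating function.
This behaviour is a family of \emph{tubes} in the sense of
Waldhausen~\cite{Wa}, and it is governed by the algebraic $K$-theory of
the sphere spectrum. Tubes were brought into Lagrangian topology by
Kragh~\cite{Kr} and in~\cite{AACK}, and were used to distinguish
Legendrians in~\cite{AIS}.

Our starting point is the construction of~\cite{OAI}. There a family of
tubes in $\R^N$, parametrized by $S^9$, is turned into a Lagrangian over
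$S^9\times S^{N-1}$ by a Legendre transform, and an exponential rescaling
makes it embedded. We borrow both devices, and also the scheme by which
the tube class obstructs an isotopy. The versions needed here are proved
in full.

That example does not transplant to $\CP^n$. If one places
$D^9\times S^{N-1}$ in a coordinate chart in the standard way, the tube
class becomes trivial, because $S^{N-1}$ is a framed boundary. Our main
step is to replace $S^{N-1}$ by a homotopy sphere $\Sigma$ representing
the stable class $\beta_1$. The Legendre transform still works, because
$\Sigma$ can be given a high-order open book structure. Placing the
construction in a chart now multiplies the tube class by $\beta_1$, and
we find a class of $p$-power order which survives this multiplication.
The result is a knotted Lagrangian disc in $T^*\R^n$.

Finally we insert this disc into $\RP^n$ and lift to the Hopf bundle,
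which is the bundle behind Biran's circle bundle construction. The lift
is a Legendrian sphere in $S^{2n+1}$ containing two copies of the knot.
Since $p$ is odd, they do not cancel.

\subsection*{Organization of the paper}

Section~\ref{S:tubes} produces the family of tubes and
Section~\ref{S:sigma} the sphere $\Sigma$. Section~\ref{S:gf} treats
generating functions. The knotted discs are built in
Section~\ref{S:discs}. The theorems are proved in
Section~\ref{S:proofs}. The proof of Theorem~\ref{T:dim} is independent
of the rest of the paper.

\section{Families of tubes}\label{S:tubes}

We put
\[
 q=2p-2,\qquad k=2q+1,\qquad m=pq-2,\qquad N=12p .
\]
Then $n=m+k=(p+2)q-1$ and $n\equiv3\pmod 4$. Since $p\geq29$, we have
$m\geq4N$.

We use Toda's computation of the $p$-primary stable stems
(see~\cite{Ra}). In positive degrees up to $n+1$ they consist of the
image of $J$ in the degrees $iq-1$, starting with $\alpha_1$, together
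with two groups of order $p$. These are generated by $\beta_1$ in degree
$m$ and by $\alpha_1\beta_1$ in degree $m+q-1$. In particular
$|\operatorname{coker}J_n|$ is prime to $p$.

\subsection{Tube functions}

A \emph{tube function} on $\R^M$ is a $C^1$ function $g$, positively
homogeneous of degree $2$, with no critical point other than $0$.
Equivalently, $0$ is a regular value of $g|_{S^{M-1}}$. Let $\T(M)$ be the
space of tube functions, with the $C^1$ topology on $S^{M-1}$. Compact
families can be approximated by families which are smooth away from the
origin, and the defining functions of a given domain form a convex set.
So for the purposes of homotopy theory we may replace $g$ by the domain
$\{g\leq0\}\cap S^{M-1}$.

Let $\T_{a,b}\subset\T(a+b)$ be the component of the form
$Q_{a,b}=-|w'|^2+|w''|^2$ on $\R^a\oplus\R^b$. The domain of this form is
$A_{a,b}\cong S^{a-1}\times D^b$. A homotopy class of families of tube
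functions is \emph{stably trivial} if it becomes trivial under
$g\mapsto g\oplus Q$ for some fixed nondegenerate quadratic form $Q$.

\subsection{Tubes and $h$-cobordisms}

For a compact manifold $V$, let $H(V)$ be the space of smooth
$h$-cobordisms on $V$, trivial along $\partial V$. Following~\cite{Wa},
we view its points as partitions of $V\times[-1,1]$ into a lower and an
upper part, standard near $\partial V\times[-1,1]$. Its loop space is the
concordance space $C(V)$. Multiplying the lower part by an interval gives
the stabilization $\sigma_+\colon H(V)\to H(V\times I)$. Conjugating by
the reflection of $[-1,1]$ gives $\sigma_-$, which multiplies the upper
part by an interval. We need two theorems.
\begin{itemize}
\item (Igusa~\cite{Ig}.) The map $\sigma_+$, and hence also $\sigma_-$,
is an isomorphism on $\pi_i$ if $\dim V\geq\max(2i+7,3i+4)$.
\item (Waldhausen--Jahren--Rognes~\cite{WJR}.) The colimit $\Hs$ of the
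spaces $H(D^d)$ under $\sigma_+$ is $\Omega^{\infty+1}\Wh$, where
$K(\Sph)\simeq\Sph\vee\Wh$.
\end{itemize}

Inserting a partition into a bicollar of $\partial A_{a,b}$, or into the
part of the bicollar over a disc, gives maps
\[
 \iota\colon H(D^{a+b-2})\longrightarrow H(\partial A_{a,b})
 \longrightarrow\T_{a,b}.
\]
The domain of $g\oplus t^2$ is the domain of $g$ times an interval, with
corners rounded. The same holds for the complementary domains of
$g\oplus(-t^2)$ and $g$. Hence $\iota$ carries $\sigma_\pm$, up to
homotopy, to the addition of $\pm t^2$.

The next lemma is the part of Waldhausen's tube fibration~\cite{Wa} that
we need.

\begin{lem}\label{L:inj}
Let $a\geq n+3$ and $b\geq a+n+3$, and write $A=A_{a,b}$. The kernel of
$\pi_nH(\partial A)\to\pi_n\T_{a,b}$ has finite order prime to $p$.
\end{lem}

\begin{proof}
Let $E$ be the space of pairs $(A',e)$, where $A'$ is a domain in
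$\T_{a,b}$ and $e\colon S^{a-1}\to\operatorname{int}A'$ is an embedding
and a homotopy equivalence. By general position,
$\operatorname{Emb}(S^{a-1},S^{a+b-1})$ is $(n+1)$-connected. So
$\pi_nE=\pi_nE_0$, where $E_0$ is the subspace on which $e$ is the
standard core $e_0$. Deleting a thin tubular neighbourhood of $e_0$ from
$A'$ gives a left homotopy inverse to $H(\partial A)\to E_0$. Thus
$\pi_nH(\partial A)$ injects into $\pi_nE$.

The forgetful map $E\to\T_{a,b}$ is a fibration. By general position,
$\pi_n$ of its fibre is $\pi_n$ of the space of self-equivalences of
$S^{a-1}$, which is the stable stem $\pi_n^s$. The image of $J$ dies in
$\pi_nE$. Indeed, given $\rho\in\pi_nO(a)$, choose $\rho'\in\pi_nO(b)$
with $\rho\oplus\rho'$ null in $O(a+b)$. Then
$(A,e_0\rho)=(\rho\oplus\rho')\cdot(A,e_0)$ is null. So the kernel of
$\pi_nE\to\pi_n\T_{a,b}$ is a quotient of $\operatorname{coker}J_n$.
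\end{proof}

\subsection{A class which survives multiplication by $\beta_1$}

The $p$-torsion of $\pi_*\Wh$ is studied in~\cite{Ro,BM}. We need one
product.

\begin{lem}\label{L:zeta}
The group $\pi_k\Hs$ is finite. It contains an element $\zeta$ of
$p$-power order with $\zeta\cdot\beta_1\neq0$ in $\pi_n\Hs$.
\end{lem}

\begin{proof}
The group $\pi_k\Hs=\pi_{k+1}\Wh$ is finitely generated, and it is
rationally zero because $k+1$ is even (see~\cite[\S1]{BM}). Now complete
all spectra at $p$. We use three theorems, all recalled
in~\cite[\S\S1--2]{BM}.
\begin{itemize}
\item The square formed by $K(\Sph)\to TC(\Sph)$ and $K(\Z)\to TC(\Z)$ is
homotopy cartesian (Dundas).
\item $TC(\Sph)\simeq\Sph\vee\Sigma\CP^\infty_{-1}$
(B\"okstedt--Hsiang--Madsen).
\item The connective cover of $TC(\Z)$ is $j\vee\Sigma j\vee\Sigma^3ku$
(B\"okstedt--Madsen).
\end{itemize}
Since $k+1=2q+2$, the groups $\pi_{k+1}TC(\Z)$, $\pi_{k+1}\Sph$ and
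$\pi_{k-1}\Sph$ vanish. Hence $\pi_{k+1}\Wh\to\pi_k\CP^\infty_{-1}$ is
onto. So is $\pi_k\CP^\infty_{-1}\to\pi_k\Sigma^\infty\CP^\infty$, because
the fibre has cells only in dimensions $-2$ and $0$. By~\cite{MNT},
$\Sigma^\infty\CP^\infty$ has a wedge summand $Y$ with one cell $e_i$ in
each dimension $2+iq$, $i\geq0$. It therefore suffices to find
$\xi\in\pi_kY$ with $\xi\beta_1\neq0$.

Write $\theta[i]$ for the stable class $\theta$ on the cell $e_i$ in the
Atiyah--Hirzebruch spectral sequence of $Y$. The class $\alpha_1[1]$ has
degree $k$. It is a permanent cycle, since $\pi_{2q-2}\Sph=0$. Let $\xi$
be an element which it detects.

If $\xi\beta_1=0$, then $\alpha_1\beta_1[1]$ is hit by a differential from
some $\theta[i]$ with $i\geq2$ and $|\theta|=(p+2-i)q-2$. By Toda's list,
$i=2$ and $\theta$ is a multiple of $\beta_1$. This differential is
multiplication by the attaching map of $e_2$ to $e_1$, which is a multiple
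of $\alpha_1$ and is detected by the Steenrod power $P^1$. If $c$
generates $H^2(\CP^\infty;\Z_p)$, with $\Z_p=\Z/p$, then $e_1$ is dual to
$c^p$, and $P^1c^p=p\,c^{2p-1}=0$. So the differential vanishes, and
$\xi\beta_1\neq0$.
\end{proof}

\begin{prop}\label{P:tube}
There is $g\in\pi_k\T_{6p,6p}$ with the following property. Let
$\beta\colon S^n\to S^k$ be a map whose stable class has nonzero
$p$-component. If $j\cdot(g\circ\beta)$ is stably trivial, then $p\mid j$.
\end{prop}

\begin{proof}
Choose increasing sequences $a_l,b_l\geq6p$ with $a_l\to\infty$ and
$b_l-a_l\to\infty$, and put $d_l=a_l+b_l-2$. As $N-2\geq3k+4$, the
stabilizations $\sigma_\pm$ leading from $(6p,6p)$ to $(a_l,b_l)$ give
isomorphisms
\[
 S_l\colon\pi_kH(D^{N-2})\to\pi_kH(D^{d_l})\cong\pi_k\Hs .
\]
These groups are finite, so after passing to a subsequence all the $S_l$
are the same isomorphism $S$. Put $g=\iota_*S^{-1}\zeta$.

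Suppose that $j\cdot(g\circ\beta)$ is stably trivial. Then it is trivial
in $\T_{a_l,b_l}$ for large $l$. Let $\zeta_l\in\pi_kH(D^{d_l})$
correspond to $\zeta$. By Lemma~\ref{L:inj}, the image of
$j\cdot(\zeta_l\circ\beta)$ in $\pi_nH(\partial A_{a_l,b_l})$ has order
prime to $p$. The manifold $\partial A_{a_l,b_l}\times I$ embeds in
$D^{d_l+1}$, so the map $H(D^{d_l})\to\Hs$ factors through
$H(\partial A_{a_l,b_l})$. Hence $j\cdot(\zeta\circ\beta)\in\pi_n\Hs$ has
order prime to $p$. But $\Hs$ is an infinite loop space, so
$\zeta\circ\beta$ is a $p$-local unit times $\zeta\cdot\beta_1$, which is
nonzero of $p$-power order. Thus $p\mid j$.
\end{proof}

\section{A homotopy sphere with an open book}\label{S:sigma}

\subsection{The Gromoll filtration}

Consider the fibration
$\Diff_\partial(D^{e+1})\to C(D^e)\to\Diff_\partial(D^e)$ and its exact
sequence
\[
 \pi_{i+1}\Diff_\partial(D^e)\xrightarrow{\lambda}
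 \pi_i\Diff_\partial(D^{e+1})\xrightarrow{c}\pi_iC(D^e)
 \xrightarrow{\partial}\pi_i\Diff_\partial(D^e).
\]
Recall that $\pi_0\Diff_\partial(D^{m-1})$ is the group $\Theta_m$ of
homotopy spheres, and that $\pi_0C(D^e)=0$ for $e\geq5$~\cite{Ce}. The
following lemma is a form of the odd-primary splitting of Burghelea and
Lashof~\cite{BL}.

\begin{lem}\label{L:gromoll}
The subgroup $2^{N-2}\Theta_m$ lies in the image of
\[
 \lambda^{N-2}\colon\pi_{N-2}\Diff_\partial(D^{m-N+1})\to\Theta_m .
\]
\end{lem}

\begin{proof}
The maps $c\partial\colon\pi_iC(D^{e+1})\to\pi_iC(D^e)$ are the first
differentials of Hatcher's spectral sequence. In the range where
$\pi_iC(D^{e-1})$ is stable, the homology of this complex at $\pi_iC(D^e)$
is the group homology $H_1(\Z_2;\pi_iC(D^{e-1}))$ of the canonical
involution~\cite[\S2]{Ha}. In particular it is killed by $2$. Take
$0\leq i\leq N-3$ and $e=m-2-i$. Then $e-1\geq m-N\geq3N$, so we are in
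the stable range by Igusa's theorem.

Let $f\in\pi_i\Diff_\partial(D^{e+1})$. Since $\partial c=0$, the element
$c(f)$ is a cycle. Hence $2c(f)=c\partial h$ for some
$h\in\pi_iC(D^{e+1})$, and $2f-\partial h=\lambda f'$ for some $f'$. We
have $\lambda\partial h=0$ if $i>0$, and $h=0$ if $i=0$. So $f'$ and $2f$
have the same image in $\Theta_m$. The lemma follows by induction on $i$.
\end{proof}

\subsection{The sphere $\Sigma$}

\begin{prop}\label{P:sigma}
There are a homotopy $m$-sphere $\Sigma$, a smooth map
$s\colon\Sigma\to\R^N$ and an embedding
$\Sigma\times D^{k-1}\subset\R^{n-1}$ such that:
\begin{enumerate}
\item $s$ is a submersion wherever $|s|\leq1$;
\item $s/|s|$ is a submersion wherever $s\neq0$;
\item the stable class of the Pontryagin--Thom map $S^{n-1}\to S^{k-1}$
has nonzero $p$-component.
\end{enumerate}
\end{prop}

\begin{proof}
At the prime $p$, the double suspension
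$\pi_{m+2i-1}S^{2i-1}\to\pi_{m+2i+1}S^{2i+1}$ is onto when $m\leq iq-2$
(see~\cite[\S1.5]{Ra}), that is, when $i\geq p$. So $\beta_1$ desuspends
to $S^{2p-1}$, and hence to $S^{k-2}$. It therefore comes from an element
$\gamma\in\pi_mG_{k-1}$ of odd order, where $G_{k-1}$ is the space of
self-equivalences of $S^{k-2}$.

Let $\Theta_f$ be the group, under connected sum, of framed homotopy
$m$-spheres in $S^{m+k-1}=S^{n-1}$. Since the codimension is at least
$3$, Levine~\cite{Le} gives an exact sequence
\[
 \Theta_f\longrightarrow\pi_mG_{k-1}\longrightarrow P_m .
\]
Here $P_m=\Z_2$, because $m\equiv2\pmod4$. The first map records the
linking map from the boundary $\Sigma\times S^{k-2}$ of a tubular
neighbourhood to the knot complement, which is homotopy equivalent to
$S^{k-2}$. Its Hopf construction is, stably and up to sign, the
Pontryagin--Thom class. Thus $\gamma$ is realized by a framed knot. Take
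$\Sigma$ to be the connected sum of $2^{N-2}$ copies of it. Then (3)
holds.

Put $d=m-N+1$. By Lemma~\ref{L:gromoll}, $\Sigma$ is obtained from
\[
 S^m=(D^N\times S^{d-1})\cup(S^{N-1}\times D^d)
\]
by replacing the second piece by a $D^d$-bundle $\pi\colon W\to S^{N-1}$
with trivialized boundary. Define $s$ on the first piece as twice the
projection to $D^N$. On $W$ put $s=\rho\cdot\pi$, where $\rho\geq2$ is a
smooth function which continues twice the radial coordinate of $D^N$.
Then (1) and (2) hold.
\end{proof}

\section{Generating functions}\label{S:gf}

\subsection{Long Legendrians}

We give $J^1\R^n$ coordinates $(x,y,z)$ and the contact form $dz-y\,dx$. A
\emph{long Legendrian} is an embedded Legendrian which agrees with the
zero section outside a compact set. Isotopies of long Legendrians are
compactly supported, so they extend to compactly supported contact
isotopies.

A smooth function $F\colon\R^n\times\R^M\to\R$ \emph{generates} $\Lambda$
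if $0$ is a regular value of $\partial_wF$ and the map
$(x,w)\mapsto(x,\partial_xF,F)$ embeds $\{\partial_wF=0\}$ onto $\Lambda$.
We call $F$ \emph{admissible} if there is a continuous family
$g_x\in\T(M)$ such that:
\begin{enumerate}
\item for large $|x|$, both $F_x$ and $g_x$ equal one fixed nondegenerate
quadratic form;
\item $\nabla F_x-\nabla g_x$ is bounded on $\R^n\times\R^M$.
\end{enumerate}
The family $g$ is determined by $F$. Its class is denoted by
$\tau(F)\in\pi_n\T(M)$.

We call $F$ \emph{normalized} if moreover $g$ is smooth for $w\neq0$ and
$F=g$ for $|w|\geq R$, for some $R$. Any admissible $F$ can be normalized
without changing $\Lambda$ or $\tau(F)$. To do this, choose a smooth family
$g'$ satisfying (1) and $|\nabla g'-\nabla g|\leq\epsilon|w|$. Then
interpolate from $F$ to $g'$ on $R/2\leq|w|\leq R$, using a cutoff with
gradient $O(1/R)$. There the new gradient is
$\nabla g+O(\epsilon|w|)+O(1)$, while $|\nabla g|\geq\delta|w|$ for a
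fixed $\delta>0$. So no critical points appear if $\epsilon$ is small and
$R$ is large.

\subsection{Transport along an isotopy}

The following is Chekanov's theorem (see~\cite{EG}), with control at
infinity. The formula in the proof is of the kind used by
Chaperon~\cite{Ch}. A Hamiltonian version appears in~\cite{OAI}.

\begin{lem}\label{L:transport}
Let $\Lambda$ have an admissible generating function $F$, and let
$\Lambda'$ be isotopic to $\Lambda$. Then $\Lambda'$ has an admissible
generating function whose class is a stabilization of $\tau(F)$.
\end{lem}

\begin{proof}
We may assume that $F$ is normalized, with radius $R$, and that
$\Lambda'=\phi(\Lambda)$ for a compactly supported contactomorphism $\phi$
which is $C^2$-close to the identity. Write $\phi(x,y,z)=(x',y',z')$, let
$\mu$ be the conformal factor of $\phi$, and put $\eta=\mu y$. Then
$(x',\eta,z)$ are global coordinates. The function
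$\Phi(x',\eta,z)=z'-z-\eta\cdot(x'-x)$ has compact support, and
\begin{equation}\label{eq:Phi}
 d\Phi=(y'-\eta)\,dx'+(x-x')\,d\eta+(\mu-1)\,dz .
\end{equation}
Define
\[
 F_1(x';w,u,\eta)=f+\eta\cdot u+\Phi(x',\eta,f),\qquad f=F(x'-u,w).
\]
By~\eqref{eq:Phi}, the fibre-critical equations are
\[
 \partial_wF=0,\qquad \partial_xF=\eta/\mu,\qquad
 x'-u=x'+\partial_\eta\Phi .
\]
They say that $(x',\eta,f)$ are the new coordinates of the point of
$\Lambda$ given by $(x'-u,w)$. They are regular, because the first one is
and because $(x',\eta)\mapsto(x,y)$ is a diffeomorphism for fixed $z$. At
a solution, $F_1=z'$ and $\partial_{x'}F_1=y'$. So $F_1$ generates
$\Lambda'$.

It remains to correct $F_1$ at infinity. Let $\theta(u)$ have compact
support and equal $u$ for $|u|\leq1+\sup|\partial_\eta\Phi|$. Let
$\kappa(w)\in[0,1]$ have compact support, equal $1$ for $|w|\leq R$, and
satisfy $|\nabla\kappa|\leq\epsilon/|w|$. Put
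\[
 F_2=\tilde f+\eta\cdot u+\kappa(w)\,\Phi(x',\eta,\tilde f),\qquad
 \tilde f=F\bigl(x'-\kappa(w)\theta(u),\,w\bigr).
\]
For $|w|\geq R$ we have $\partial_xF=O(|w|^2)$. So
$|\partial_w\tilde f|\geq\delta|w|/2$ if $\epsilon$ is small, and then
\[
 \partial_wF_2=(1+\kappa\,\partial_z\Phi)\,\partial_w\tilde f
 +\Phi\,\nabla\kappa\neq0 .
\]
For $|w|\leq R$, the equation $\partial_\eta F_2=0$ puts $u$ in the region
where $\theta(u)=u$. Hence $F_1$ and $F_2$ have the same fibre-critical
set and agree near it. Finally, $F_2-g_{x'}(w)-\eta\cdot u$ has bounded
fibre gradient, and it vanishes for large $|x'|$. So $F_2$ is admissible,
with family $g\oplus(\eta\cdot u)$.
\end{proof}

\subsection{Generating functions of the zero section}

The next statement is the analogue of the one-critical-point proposition
of~\cite{OAI}; see also~\cite{Kr}. We give a direct proof.

\begin{lem}\label{L:zero}
If an admissible function $F$ generates the zero section of $J^1\R^n$,
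then $\tau(F)$ is stably trivial.
\end{lem}

\begin{proof}
Each $F_x$ has exactly one critical point. It is nondegenerate and has
value $0$. After adding a quadratic form, we may assume that its Hessian
has $a$ negative and $b$ positive directions, with $b\geq n+2$ and
$a\geq b+n+3$. We may also assume that $F$ is normalized. We regard $x$ as
a point of $S^n$. On $\R^M\times\R$ put
\[
 G_x(w,t)=
 \begin{cases}
  t^2F_x(w/t), & t>0,\\
  g_x(w)+t^2, & t\leq0 .
 \end{cases}
\]
This function is $C^1$ and homogeneous of degree $2$. Its restriction to
$S^M$ has a single critical point $o_x$ at level $0$. The point $o_x$ lies
in $\{t>0\}$ and is nondegenerate, of the same signature. Thus for small
$\delta>0$ the restrictions $G\pm\delta$ are families of tube functions.
We first identify their homotopy classes.

Write $t_\pm=\max(\pm t,0)$. For small $\delta$, linear interpolation joins
$G\pm\delta$ to $G\pm\delta t_+^2$ through tube functions. The function
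$G+ct_+^2$ is a tube function for every $c\neq0$. When $|c|$ is large we
may also deform $F$ linearly to $g$ in the formula for $G$, since the
critical values of the intermediate functions stay bounded. Therefore
\[
 G+\delta\simeq g\oplus t^2,\qquad G-\delta\simeq g-t|t| .
\]
The linear homotopy from $g-t|t|$ to $-t\,|(w,t)|$ has negative
$t$-derivative at all times after the initial one. So $G-\delta$ is
homotopic to the constant family of hemispheres.

Smooth $G$ by a $C^1$-small change away from $o_x$. By Morse theory,
$\{G\geq-\delta\}$ is obtained from $\{G\geq\delta\}$ by attaching a
$b$-handle. Its core is the ascending disc of $o_x$, which is neatly
embedded in $\{G\leq\delta\}$. All of this holds continuously in $x$. By
the previous paragraph and isotopy extension, we may assume that
$\{G\leq\delta\}$ is a fixed hemisphere $D^M$. Then $\{G\geq-\delta\}$ is
the other hemisphere together with a tubular neighbourhood of the core,
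with corners rounded. So the homotopy class of $G+\delta$ depends only on
the family of cores.

The cores form the disc bundle of a vector bundle of rank $b$ over $S^n$.
This bundle is trivial, because $n\equiv3\pmod4$ and so
$\pi_nBO(b)=\pi_nBO=0$. The space of neat embeddings $D^b\to D^{a+b}$ is
$n$-connected by general position. Hence the family of cores is
null-homotopic, and so is $G+\delta\simeq g\oplus t^2$.
\end{proof}

\section{Knotted Lagrangian discs}\label{S:discs}

Consider a loop of long Legendrians in $J^1\R^{n-1}$, based at the zero
section and stationary for $t\notin[0,1]$. Parametrize it by
$u\mapsto(x_t(u),y_t(u),z_t(u))$, starting from the identity. Its
\emph{trace} is the long Legendrian
\[
 \{(x_t,t;\,y_t,h_t;\,z_t)\}\subset J^1\R^n,\qquad
 h_t=\dot z_t-y_t\cdot\dot x_t .
\]
Homotopic loops have isotopic traces. Concatenating loops places their
traces side by side. Reversing a loop replaces its trace by the mirror
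image under a reflection of $\R^n$. If the slices $F(\cdot,t,\cdot)$ of a
function $F$ generate the loop, then $F$ generates the trace.

\subsection{The Legendre transform over $\Sigma$}

\begin{prop}\label{P:loop}
There is a loop whose trace has an admissible generating function $F$ such
that $j\cdot\tau(F)$ is stably trivial only if $p\mid j$.
\end{prop}

\begin{proof}
Write $Q=Q_{6p,6p}$ as $Q(w)=\langle Bw,w\rangle$, where $B$ is diagonal
with entries $\pm1$. Represent the class of Proposition~\ref{P:tube} by a
smooth family $g_v$, where $v\in D^{k-1}\times[0,1]$ and $g_v=Q$ for $v$
near the boundary. Put $\tilde g_v=\chi Q+(1-\chi)g_v$. Here $\chi(w)$ is
a cutoff equal to $1$ near $0$, scaled so that $|\nabla\tilde g_v|\leq1$ on
its support. With $\Sigma$ and $s$ as in Proposition~\ref{P:sigma}, define
\[
 f_v(\sigma,w)=\tilde g_v(w)-2\langle s(\sigma),w\rangle+Q(s(\sigma)),
 \qquad(\sigma,w)\in\Sigma\times\R^N .
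\]

We claim that each $f_v$ generates a closed embedded Legendrian in
$J^1\Sigma$. The critical equation is $\nabla\tilde g_v(w)=2s(\sigma)$, and
its solution set is compact. At a solution, the covector is
$-2(ds)^*w+d(Q\circ s)$. There are two cases.

Suppose $|s(\sigma)|\leq1$. Then $ds$ is onto. So the equation is regular,
and the covector determines $w$.

Suppose $|s(\sigma)|>1$. Then $\tilde g_v=g_v$ near $w$, and Euler's
identity gives
\[
 \operatorname{Hess}g_v(w)\,w=2s(\sigma),\qquad
 f_v=-\langle s(\sigma),w\rangle+Q(s(\sigma)).
\]
By property (2) of $s$, we have
$\operatorname{im}ds+\R\,s(\sigma)=\R^N$. So the equation is again regular.
The covector and the value of $f_v$ together determine $(ds)^*w$ and
$\langle s(\sigma),w\rangle$, and hence $w$. This proves the claim.

For $v$ near the boundary, $f_v=Q(w-Bs(\sigma))$. Hence the function
$F(\sigma,v,w)=f_v(\sigma,w+Bs(\sigma))$, defined over
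\[
 \Sigma\times D^{k-1}\times[0,1]\subset\R^{n-1}\times\R,
\]
extends by $Q(w)$ to all of $\R^n$. By the claim, each slice
$t=\mathrm{const}$ generates an embedded long Legendrian in
$J^1\R^{n-1}$. These form a loop, and $F$ generates its trace.

Since $\nabla g_v$ is uniformly Lipschitz, $F$ is admissible, with family
$g_v$. Thus $\tau(F)=g\circ\beta$, where $\beta\colon S^n\to S^k$ is the
suspension of the Pontryagin--Thom map of $\Sigma$. Now apply
Proposition~\ref{P:tube}.
\end{proof}

For $j\in\Z$, let $\Lambda(j)$ be the trace of the $j$-th power of this
loop.

\begin{cor}\label{C:distinct}
If $\Lambda(i)$ and $\Lambda(j)$ are isotopic, then $i\equiv j\pmod p$.
\end{cor}

\begin{proof}
Assume $i>j$. After a dilation, we can perform the isotopy next to a copy
of $\Lambda(-j)$. It follows that $\Lambda(i-j)$ is isotopic to the zero
section. Placing $i-j$ copies of $F$ side by side gives an admissible
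generating function for $\Lambda(i-j)$, of class $(i-j)\tau(F)$. By
Lemmas~\ref{L:transport} and~\ref{L:zero}, this class is stably trivial.
\end{proof}

\subsection{Removing the double points}

Put $\vartheta=|\Theta_n|$. This number is prime to $p$. Indeed, write
$n+1=4i$. By~\cite{KM}, the odd part of $\vartheta$ divides the product of
$|\operatorname{coker}J_n|$, of $2^{2i-1}-1$, and of the numerator of
$B_{2i}/i$. Here $B_{2i}$ is the Bernoulli number. Since $p-1$ divides
$2i$, we have $2^{2i}-2\equiv-1\pmod p$, and $p$ divides the denominator
of $B_{2i}$ by von Staudt's theorem. So none of the three factors is
divisible by $p$.

\begin{prop}\label{P:disc}
For each $j\geq1$, the long Legendrian $\Lambda(j\vartheta)$ is isotopic to
one whose projection $K_j\subset T^*\R^n$ is an embedded Lagrangian.
Moreover, $K_j$ is smoothly isotopic to the zero section by a compactly
supported isotopy.
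\end{prop}

\begin{proof}
For $c\geq0$, multiplication of $1$-jets by the function $e^{ct}$ is a
contactomorphism of $J^1\R^n$ which preserves the zero section. It takes
the trace to an isotopic long Legendrian, whose projection is
\[
 (u,t)\longmapsto\bigl(x_t,\,t;\;e^{ct}y_t,\;e^{ct}(cz_t+h_t)\bigr).
\]
For large $c$, the maps $u\mapsto(x_t,y_t,z_t+h_t/c)$ are uniformly
$C^1$-small, compactly supported perturbations of proper embeddings. So
they are injective, and the projection is an embedding.

At the end of the loop, the parametrization differs from the identity by a
compactly supported diffeomorphism of $\R^{n-1}$. Its isotopy class lies
in $\pi_0\Diff_\partial(D^{n-1})=\Theta_n$, and it is trivial for the
$j\vartheta$-th power of the loop. So $K_j$ is the image of an embedding
$\R^n\to\R^{2n}$ which is standard outside a compact set. Every such
embedding is unknotted, by Haefliger's theorem~\cite{Hae}.
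\end{proof}

\subsection{Closing up a long Legendrian}

Let $S=S^{2n+1}\cap\R^{n+1}$ be the standard Legendrian sphere. All contact
maps in this subsection preserve the coorientation. By a \emph{chart} we
mean a contact embedding into $S^{2n+1}$ of a neighbourhood of
$0\in J^1\R^n$, under which $S$ corresponds to the zero section. Put
$\delta_\epsilon(x,y,z)=(\epsilon x,\epsilon y,\epsilon^2z)$. Given a long
Legendrian $\Lambda$, we insert $\delta_\epsilon\Lambda$ into $S$ by means
of a chart, with $\epsilon$ small. We denote the resulting closed
Legendrian by $S(\Lambda)$.

\begin{lem}\label{L:closure}
Up to contactomorphisms of $S^{2n+1}$, the Legendrian $S(\Lambda)$ depends
only on the isotopy class of $\Lambda$. If a contactomorphism takes
$S(\Lambda)$ to $S(\Lambda')$, then $\Lambda$ is isotopic to $\Lambda'$ or
to its mirror image.
\end{lem}

\begin{proof}
Let $\psi$ be a germ of contactomorphism of $(J^1\R^n,0)$ which preserves
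the zero section and its orientation. The family
$\delta_\epsilon^{-1}\psi\delta_\epsilon$ extends smoothly to
$\epsilon=0$. The limit commutes with dilations, and it is determined by a
conformally symplectic linear map preserving the oriented Lagrangian
subspace $\R^n$. Such linear maps form a connected group. So $\psi$ is
joined to the identity through germs of the same kind. The contact
Hamiltonian of this path vanishes on the zero section. Cutting it off, we
extend $\psi$ to a contactomorphism which preserves the zero section and
has support in an arbitrarily small neighbourhood of $0$.

The group $O(n+1)$ acts transitively on the oriented tangent spaces of
$S$. Together with the previous paragraph, this shows that any two charts
differ near $0$ by a contactomorphism of $(S^{2n+1},S)$. The first
assertion follows.

For the second assertion, fix $o\in S$. The Cayley transform identifies
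$(S^{2n+1}\setminus o,\,S\setminus o)$ with $J^1\R^n$ and its zero section.
So we may take $S(\Lambda)=\Lambda\cup\{o\}$ and
$S(\Lambda')=\Lambda'\cup\{o\}$. Let $\psi$ take the first to the second.
After composing with a contact isotopy which preserves $S(\Lambda')$, we
have $\psi(o)=o$. After composing with a reflection if necessary, which
replaces $\Lambda'$ by its mirror image, $\psi$ preserves the orientation
of $S$ at $o$. By the first paragraph, we may then assume that $\psi$ is
the identity near $o$.

Now $\psi$ is a compactly supported contactomorphism of $J^1\R^n$ with
$\psi(\Lambda)=\Lambda'$. Let $\psi_t$ be its conjugate by the translation
$z\mapsto z+t$. For large $t$, the support of $\psi_t$ misses $\Lambda$. So
$\psi_t(\Lambda)$ is an isotopy from $\Lambda'$ to $\Lambda$.
\end{proof}

Combining this with Corollary~\ref{C:distinct}, we obtain:

\begin{cor}\label{C:closed}
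If a contactomorphism of $S^{2n+1}$ takes $S(\Lambda(i))$ to
$S(\Lambda(j))$, then $i\equiv\pm j\pmod p$.
\end{cor}

\section{Proof of the main results}\label{S:proofs}

Let $L$ be a Lagrangian of dimension $n$, and choose a coordinate chart
$\R^n\subset L$ and a Weinstein neighbourhood of $L$. After shrinking $K_j$
along the cotangent fibres, we can replace the chart by $K_j$. We say that
the new Lagrangian is obtained by \emph{inserting} $K_j$. If we shrink
enough, then by Proposition~\ref{P:disc} it is diffeomorphic to $L$ and
smoothly isotopic to $L$.

\begin{proof}[\textbf{Proof of Theorem~\ref{T:cpn}}]
For $j\geq1$, let $L_j$ be obtained from $\RP^n$ by inserting $K_j$. Then
statement~(1) holds.

The contact form of $S^{2n+1}$ is a connection on the Hopf bundle, and it
is flat over every Lagrangian. A neighbourhood of $S$ is identified with a
neighbourhood of the zero section in $J^1S^n$, in such a way that the Hopf
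map becomes $J^1S^n\to T^*S^n\to T^*\RP^n$. So one horizontal leaf
$\tilde L_j$ over $L_j$ is obtained from $S$ by inserting the Legendrian
lift of $K_j$ over two antipodal discs. The other leaves are rotations of
this one.

Since $n$ is odd, the antipodal map preserves the orientation of $S^n$. An
isotopy of $S^n$ therefore brings the two insertions side by side in one
chart, with the same orientation. Hence $\tilde L_j$ is Legendrian isotopic
to $S(\Lambda(2j\vartheta))$. This also holds for $j=0$.

Suppose that a symplectomorphism takes $L_i$ to $L_j$. As $\CP^n$ is simply
connected, it lifts to an automorphism of the Hopf bundle which preserves
the connection. This lift is a contactomorphism, and after a rotation it
takes $\tilde L_i$ to $\tilde L_j$. By Corollary~\ref{C:closed},
$2i\vartheta\equiv\pm2j\vartheta\pmod p$. Since $2\vartheta$ is prime to
$p$ and $0\leq i,j\leq(p-1)/2$, we get $i=j$.
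\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{T:dim}}]
Put $M=\CP^r\times X$ and $\ell=\dim L$. The symplectic form is nonzero on
the generator of $\pi_2(M)=\Z$, so the map $\pi_2(L)\to\pi_2(M)$ vanishes.
Since $L$ is simply connected, it is monotone with minimal Maslov number
$N_L=2r+2\geq4$. Moreover, the class $h=[\CP^{r-1}\times X]$ has zero
intersection product with $[L]$ in $H_{\ell-2}(L;\Z_2)$.

We use the pearl complex of Biran and Cornea~\cite{BC2}, over the
\emph{polynomial} ring $\Z_2[t]$ with $\deg t=-N_L$. It is freely generated
by the critical points of a Morse function on $L$. Its differential is
$d=\partial_0+t\partial_1+\cdots$, where $\partial_0$ is the Morse
differential and $\partial_i$ raises the index by $iN_L-1$. Its homology
$Q^+H(L)$ is a module over the quantum homology of $M$ with coefficients in
$\Z_2[t]$. Modulo $t$, the action is the classical intersection product.
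Since $\pi_2(X)=0$, we have $h^{*(r+1)}=t\,[M]$.

Choose the Morse function with a single local maximum $u$, which is then a
cycle. Chains of degree greater than $\ell-N_L$ contain no powers of $t$,
and $d=\partial_0$ in degrees $\ell-1$ and $\ell-2$. Thus
$Q^+H_{\ell-2}(L)=H_{\ell-2}(L;\Z_2)$, and $h\cdot[u]$ is the classical
product, which vanishes. It follows that
\[
 t\,[u]=h^{*(r+1)}\cdot[u]=0 .
\]
So $tu=dy$ for a Morse chain $y$ of index $\ell+1-N_L$, and in particular
$\partial_0y=0$. Suppose that $y=\partial_0y'$. For $i\geq1$ the chain
$\partial_iy'$ has index greater than $\ell$, so it vanishes. Hence $y=dy'$
and $dy=0$, a contradiction. Therefore $H_{\ell-2r-1}(L;\Z_2)\neq0$, and by
Poincar\'e duality $H^{2r+1}(L;\Z_2)\neq0$.

If $L$ is a sphere and $\dim X>0$, then $L$ is simply connected and the
above forces $\ell=2r+1$, that is, $\dim_\C X=r+1$. If $X$ is a point, a
Lagrangian sphere is simply connected for $r\geq2$ and is excluded in the
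same way. (As usual, the circle in $\CP^1$ is not counted as a Lagrangian
sphere.)
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{T:sphere}}]
Insert $K_1$ into the standard sphere. A Lagrangian isotopy of spheres
lifts from the torus to its universal cover, and translations are isotopic
to the identity. So it suffices to treat $X=\C^{r+1}$.

Let $\lambda_0$ be the radial Liouville form. The prequantization of
$\CP^r\times\C^{r+1}$ is $S^{2r+1}\times\C^{r+1}$, with contact form
$\lambda_0\oplus\lambda_0$. The map $(z,w)\mapsto(z,w)/\sqrt{1+|w|^2}$ is a
contact embedding of this manifold into $S^{2n+1}$. It takes the Legendrian
lift $\{(z,\bar z)\}$ of the standard sphere to the unit sphere of a
Lagrangian subspace, that is, to a unitary image of $S$. So it takes the
lift of the new sphere to a Legendrian which is contactomorphic to
$S(\Lambda(\vartheta))$.

A Lagrangian isotopy of spheres lifts to a Legendrian isotopy. If the two
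spheres were Lagrangian isotopic, $S(\Lambda(\vartheta))$ would thus be
contactomorphic to $S$. This contradicts Corollary~\ref{C:closed}.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{T:nearby}}]
Insert $K_1$ into the zero section. A Hamiltonian isotopy from the result
to the zero section would lift to a Legendrian isotopy in $J^1S^n$. After
scaling the fibres, this isotopy takes place in the neighbourhood of the
zero section which we identified with a neighbourhood of
$S\subset S^{2n+1}$. For $T^*S^n$ it would join $S(\Lambda(\vartheta))$ to
$S$, and for $T^*\RP^n$ it would join $S(\Lambda(2\vartheta))$ to $S$. Both
are excluded by Corollary~\ref{C:closed}.
\end{proof}

\end{document}
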